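\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\mathrm{H}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
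\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\tv}[1]{\overrightarrow{#1}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\dlog}{dlog}

\title{Zero-cycles over unramified $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14C25; Secondary 14F22, 14G20, 19D45}

\begin{document}

\begin{abstract}
Let $X$ be a projective variety with good reduction over a finite unramified extension of $\Q_p$, with $p$ odd. We compute the Chow group of zero-cycles on $X$ modulo its maximal divisible subgroup. This proves, for all odd $p$, a conjecture of Gazaki and Hiranouchi on the divisibility of Albanese kernels. We also show that, for $p$ odd, the Brauer group detects zero-cycles modulo the maximal divisible subgroup on all varieties with good reduction over a $p$-adic field if and only if that field is unramified.
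\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finite extension of $\Q_p$, with ring of integers $\O$ and residue field $\F$. Let $X$ be a smooth, projective, geometrically connected variety of dimension $d\geq1$ over $k$. Write $A_0(X)\subset\CH_0(X)$ for the group of zero-cycle classes of degree zero, and $T(X)\subset A_0(X)$ for the kernel of the Albanese map. We say that $X$ has \emph{good reduction} if it is the generic fibre of a smooth projective scheme $\X/\O$, whose special fibre we then call $Y$. In that case the kernel of the specialisation map
\[
\spe\colon\CH_0(X)\to\CH_0(Y)
\]
is divisible by every integer prime to $p$, by a theorem of Saito and Sato~\cite{SS}, and $\CH_0(Y)$ is described by class field theory~\cite{KS}. In this article we determine what happens at $p$, when $p$ is odd and $k$ is unramified over $\Q_p$.

The answer is expressed in terms of torsors. Let $\Pi=\pi_1^{\mathrm{ab}}(\bar X)$ be the abelianised geometric fundamental group; its torsion subgroup $\Pi_\tors$ is finite and Cartier dual to $\NS(\bar X)_\tors$. For $n\geq1$, evaluating a torsor of geometric type $\Pi\to\Pi/n$ on zero-cycles gives a homomorphism
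\[
\alpha_n\colon A_0(X)/n\to\H^1(k,\Pi/n)
\]
(see Section~\ref{sec:torsors}).

\begin{bigtheorem}\label{thm:main}
Let $p$ be odd, let $k/\Q_p$ be unramified, and suppose that $X$ has good reduction. Then $\Pi/n$ and $\Pi_\tors$ extend uniquely to finite flat group schemes $G_n$ and $G_\tors$ over $\O$, and the following hold.
\begin{enumerate}
\item\label{it:modn} For every $n\geq1$, the map $\alpha_n$ is an isomorphism from $A_0(X)/n$ onto the subgroup $\H^1(\O,G_n)$ of $\H^1(k,\Pi/n)$.
\item\label{it:div} The group $\bigcap_n nA_0(X)$ is divisible, and $T(X)$ is the direct sum of this group and a finite group isomorphic to $\H^1(\O,G_\tors)$.
\end{enumerate}
In particular, if $\NS(\bar X)$ is torsion-free then $T(X)$ is divisible.
\end{bigtheorem}

\begin{remark}
\begin{enumerate}
\item There is no condition on the dimension of $X$, and $Y$ need not be ordinary.
\item Colliot-Th\'el\`ene~\cite{CT} and Raskind--Spiess~\cite{RS} conjectured that $T(X)$ is always the direct sum of a finite group and a divisible group. The results at $p$ in the literature mostly concern products of curves, abelian varieties and varieties dominated by them, with restrictions on the reduction type: a mixture of ordinary and multiplicative reduction in~\cite{RS}, and at most one supersingular elliptic factor in~\cite{GL}. See~\cite{GR} for a recent account. We do not address that conjecture for ramified $k$ or for general varieties with bad reduction.
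\end{enumerate}
\end{remark}

The main step towards Theorem~\ref{thm:main} is a description of the characters of order $p$ of $\ker(\spe)$. Let $\O'$ be the ring of integers of a finite unramified extension of $k$, with residue field $\F'$. A point $P\in\X(\O')$ has a class $[P]\in\CH_0(X)$, and two points $P,Q\in\X(\O')$ with the same reduction differ modulo $p^2$ by a tangent vector $\tv{PQ}$ to $Y$.

\begin{bigtheorem}\label{thm:form}
Under the hypotheses of Theorem~\ref{thm:main}, let $\chi\colon\ker(\spe)\to\F_p$ be a homomorphism. There is a unique $\beta\in\H^0(Y,\Omega^1_Y)$ such that
\[
\chi([Q]-[P])=\Tr_{\F'/\F_p}\beta(\tv{PQ})
\]
for all $\O'$ and all $P,Q\in\X(\O')$ with the same reduction. The resulting homomorphism $\Hom(\ker(\spe),\F_p)\to\H^0(Y,\Omega^1_Y)$ is injective.
\end{bigtheorem}

For characters defined by Brauer classes, a formula of this shape is due to Bright and Newton~\cite[Theorem~B]{BN}, with $\beta$ a component of the refined Swan conductor. Here $\chi$ is not known in advance to come from cohomology, so $\beta$ has to be assembled from its restrictions to curves. In this respect Theorem~\ref{thm:form} is an analogue of the cycle conductor of Kerz and Saito~\cite{KeS} for varieties over finite fields.

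\subsection*{Applications to products of curves and to the Brauer group}

The following conjecture was put forward in~\cite{GH}.

\begin{conjecture}[Gazaki--Hiranouchi]\label{conj:GH}
Let $k/\Q_p$ be finite and unramified, and let $X$ be a product of smooth, projective, geometrically connected curves over $k$. If $X(k)\neq\emptyset$ and the Albanese variety of $X$ has good reduction, then $T(X)$ is $p$-divisible.
\end{conjecture}

Gazaki and Hiranouchi proved this, for odd $p$, for a large family of products of elliptic curves. Our next result settles it. We write $K(k;A_1,\dots,A_r)$ for the $K$-group of Somekawa~\cite{So}.

\begin{bigtheorem}\label{thm:GH}
Let $p$ be odd and let $k/\Q_p$ be unramified. If $r\geq2$ and $A_1,\dots,A_r$ are abelian varieties over $k$ with good reduction, then $K(k;A_1,\dots,A_r)$ is divisible. Conjecture~\ref{conj:GH} is true for every odd $p$.
\end{bigtheorem}

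The prime $2$ has to be excluded: see Remark~\ref{rmk:two}.

Next we consider the Brauer--Manin pairing $\CH_0(X)\times\Br X\to\Q/\Z$, whose left kernel contains every divisible subgroup of $\CH_0(X)$. For curves the left kernel is zero~\cite{Li}. Parimala and Suresh~\cite{PS} found a surface with bad reduction for which it is larger than the maximal divisible subgroup; see~\cite{EW,KR} for later work on this kernel. For varieties with good reduction there is no such phenomenon away from $p$, by~\cite{SS,KS}. This leaves the following question.

\begin{question}\label{q:left}
If $X$ has good reduction, is the left kernel of the Brauer--Manin pairing equal to the maximal divisible subgroup of $\CH_0(X)$?
\end{question}

For odd $p$ we determine exactly the fields over which the answer is yes.

\begin{bigtheorem}\label{thm:Br}
Let $p$ be odd and let $k$ be a finite extension of $\Q_p$. The following are equivalent.
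\begin{enumerate}
\item\label{it:unr} The extension $k/\Q_p$ is unramified.
\item\label{it:left} Question~\ref{q:left} has a positive answer for every $X/k$ with good reduction.
\item\label{it:cycle} The cycle class map $\CH_0(X)/n\to\H^{2d}(X,\mu_n^{\otimes d})$ is injective for every $X/k$ with good reduction and every $n\geq1$.
\end{enumerate}
\end{bigtheorem}

A variety over a number field satisfies the hypotheses of Theorem~\ref{thm:main} at almost every place, so we obtain the following consequence.

\begin{corollary}
Let $V$ be a smooth, projective, geometrically connected variety over a number field $L$. For all but finitely many places $v$, the left kernel of the Brauer--Manin pairing on $V_{L_v}$ is divisible. If $\NS(\bar V)$ is torsion-free, then $T(V_{L_v})$ is divisible for all but finitely many $v$. In both statements it suffices to exclude the infinite places, the places of bad reduction, and the places dividing twice the discriminant of $L$.
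\end{corollary}

\subsection*{Outline of the paper}
In Section~\ref{sec:curves} we use relative curves to find generators for $\ker(\spe)$. Section~\ref{sec:Hartogs} contains a criterion for a field of covectors on affine space in characteristic $p$ to be algebraic, which is applied in Section~\ref{sec:form} to prove Theorem~\ref{thm:form}. In Section~\ref{sec:main} we prove Theorem~\ref{thm:main}, first by a dimension count when $\Pi$ is torsion-free, and then in general by passing to a torsor under an abelian scheme. Section~\ref{sec:ramified} constructs the counterexamples over ramified fields. Theorems~\ref{thm:GH} and~\ref{thm:Br} are proved in Section~\ref{sec:apps}.

\subsection*{Notation}
Except in Remark~\ref{rmk:two}, the prime $p$ is odd. In Sections~\ref{sec:curves}, \ref{sec:form} and~\ref{sec:main} the field $k$ is unramified over $\Q_p$. The letters $k'$, $\O'$, $\F'$ always denote a finite unramified extension of $k$, its ring of integers and its residue field. For $P\in\X(\O')$, the class $[P]$ is the push-forward of the fundamental cycle along $\Spec k'\to X$, and so has degree $[k':k]$. If $P,Q\in\X(\O')$ both reduce to $y\in Y(\F')$, the vector $\tv{PQ}\in T_yY$ is characterised by
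\[
f(Q)-f(P)\equiv p\cdot df(\tv{PQ})\pmod{p^2}
\]
for functions $f$ regular at $y$. For fixed $P$, every tangent vector at $y$ arises in this way; see~\cite[Lemma~7.1]{BN}. Cohomology with coefficients in a group scheme is fppf cohomology.

\section{Curves in the model}\label{sec:curves}

In this section $\X$ is any smooth projective $\O$-scheme of pure relative dimension $d\geq1$, with fibres $X$ and $Y$.

\subsection{Smooth curves}
We use Poonen's Bertini theorem~\cite[Theorem~1.2]{Po} in the following form: a smooth projective variety over a finite field has hypersurface sections of every sufficiently large degree that have a prescribed equation on a given finite subscheme and are smooth away from that subscheme.

\begin{lemma}\label{lem:smoothcurve}
Let $Z=\Spec\O'[t]/(h)$ with $h$ monic and non-constant, and let $Z\to\X$ be an $\O$-morphism. Then $Z\subset\X\times_\O\P^1_{\O'}$ is contained in a closed subscheme $\cC$ that is a smooth projective curve over $\O'$.
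\end{lemma}

\begin{proof}
It is enough to show that, if $Z$ lies in a smooth projective $\O'$-scheme $\mathcal W$ of relative dimension at least $2$, then it lies in a smooth hypersurface section of $\mathcal W$. The special fibre $Z_0$ has embedding dimension at most $1$. So, at each of its points $z$, its ideal in $\mathcal W_{\F'}$ has an element outside $\mathfrak m_z^2$. Prescribing these elements on large enough infinitesimal neighbourhoods, we find smooth hypersurface sections of $\mathcal W_{\F'}$ containing $Z_0$, of every large degree. As $Z$ is flat over $\O'$, its ideal sheaf reduces to that of $Z_0$. By Serre vanishing such a hypersurface lifts to one containing $Z$, and the lifted section is smooth over $\O'$.
\end{proof}

\begin{lemma}\label{lem:unramified}
The classes $[P]$, for $P\in\X(\O')$ and varying $\O'$, generate $\CH_0(X)$.
\end{lemma}

\begin{proof}
Let $x\in X$ be a closed point with residue field $L$. It extends to a morphism $\Spec\O_L\to\X$, and $\O_L$ is generated by one element over $\O$. By Lemma~\ref{lem:smoothcurve}, the class of $x$ comes from a line bundle on a smooth projective curve $\cC$ over $\O$ mapping to $\X$. The group $\Pic\cC$ is generated by very ample bundles $\mathcal L$. For all large $j$, the restriction of $\mathcal L^j$ to the special fibre has a section with reduced zero scheme, and this section lifts to $\cC$. Thus $\mathcal L=\mathcal L^{j+1}\otimes\mathcal L^{-j}$ is represented by a difference of divisors that are finite \'etale over $\O$.
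\end{proof}

\subsection{Admissible curves}

\begin{definition}
An \emph{admissible curve} is an $\O$-morphism $g\colon\cC\to\X$, where $\cC$ is flat and projective over $\O$ and its special fibre $C$ is reduced of pure dimension one. We put $\Pic^1\cC=\ker(\Pic\cC\to\Pic C)$. We write $g_*\colon\Pic\cC\to\CH_0(X)$ for the first Chern class on the generic fibre followed by push-forward.
\end{definition}

We do not ask that $C$ be geometrically connected, so such curves over $\O'$ are also admissible over $\O$. Let $\omega_C$ be the dualising sheaf of $C$. Serre duality followed by $\Tr_{\F/\F_p}$ gives a perfect pairing of finite groups
\[
\langle\ ,\ \rangle\colon\H^1(C,\O_C)\times\H^0(C,\omega_C)\to\F_p,
\]
whose sign we fix so that the next lemma holds. Note that $\H^1(\cC,\O_\cC)/p=\H^1(C,\O_C)$.

\begin{lemma}\label{lem:exp}
Let $g\colon\cC\to\X$ be admissible. There is a surjective homomorphism $\epsilon\colon\H^1(\cC,\O_\cC)\to\Pic^1\cC$ with the following property. If $P,Q\in\cC(\O')$ reduce to the same smooth point of $C$, then $[gQ]-[gP]=g_*\epsilon(a)$ for an element $a$ whose reduction $\bar a$ satisfies
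\[
\langle\bar a,\omega\rangle=\Tr_{\F'/\F_p}\omega(\tv{PQ})\qquad\text{for all }\omega\in\H^0(C,\omega_C).
\]
As $\O'$, $P$ and $Q$ vary, the elements $\bar a$ generate the group $\H^1(C,\O_C)$.
\end{lemma}

\begin{proof}
By the existence theorem and the theorem on formal functions, we may compute on the $p$-adic completion $\hat\cC$. Since $p$ is odd, $a\mapsto\exp(pa)$ is an isomorphism from $\O_{\hat\cC}$ onto the kernel of $\O_{\hat\cC}^\times\to\O_C^\times$. Taking $\H^1$ gives $\epsilon$.

Suppose first that $\O'=\O$. Let $y$ be the reduction of $P$, let $t$ be a local equation for $P$, and write $t(Q)=pc$, so that $\tv{PQ}=\bar c\,\partial_t$. The bundle $\O(Q-P)$ is obtained by gluing trivial bundles on a small neighbourhood of $y$ and on $\hat\cC\setminus\{y\}$ by means of the unit $1-pc/t$. We have
\[
-\frac1p\log\Bigl(1-\frac{pc}{t}\Bigr)=\sum_{j\geq1}\frac{p^{j-1}c^j}{jt^j}\equiv\frac ct\pmod p,
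\]
again because $p$ is odd. So, up to a universal sign, $\bar a$ is the class of the principal part $\bar c/t$ at $y$. Its Serre pairing with $\omega$ is the residue of $\bar c\,\omega/t$, which is $\omega(\tv{PQ})$. For general $\O'$, apply this to $\cC_{\O'}$ and take the norm, which corresponds under $\epsilon$ to the trace.

Finally, suppose that $\omega$ is orthogonal to all the $\bar a$. By non-degeneracy of the trace it vanishes at every smooth closed point of $C$. As $C$ is reduced, $\omega_C$ has no non-zero section with finite support, so $\omega=0$.
\end{proof}

\subsection{The kernel of specialisation}
The proof of the next proposition lifts zero-cycles from the special fibre, as is done by Kerz, Esnault and Wittenberg in~\cite{KEW}.

\begin{proposition}\label{prop:kernel}
The group $K=\ker(\spe)$ is generated by the subgroups $g_*\Pic^1\cC$ for admissible curves $g$. It is divisible by every prime $\ell\neq p$, and $K/p$ is generated by the classes $[Q]-[P]$ with $P,Q\in\X(\O')$ having the same reduction.
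\end{proposition}

\begin{proof}
The second sentence follows from the first by Lemma~\ref{lem:exp}. Let $K'$ be the subgroup generated by the $g_*\Pic^1\cC$. Specialisation commutes with Chern classes and push-forward, so $K'\subset K$.

Two points $P,Q\in\X(\O')$ with the same reduction define a morphism to $\X$ from the spectrum of $\O'\times_{\F'}\O'\cong\O'[t]/(t^2-pt)$. By Lemma~\ref{lem:smoothcurve}, $[Q]-[P]$ lies in $K'$. Lifting each closed point of $Y$ to an unramified point with the same residue field therefore gives a well-defined homomorphism
\[
\lambda\colon Z_0(Y)\to\CH_0(X)/K'.
\]
It is surjective by Lemma~\ref{lem:unramified}, it commutes with push-forward along morphisms of smooth projective $\O$-schemes, and $\spe\circ\lambda$ is the natural map to $\CH_0(Y)$. It remains to show that $\lambda$ respects rational equivalence.

The normalisation of a curve in $Y$ embeds in $Y\times\P^N$ for some $N\geq1$. Replacing $\X$ by $\X\times\P^N$, we may assume $d\geq2$, and we need only show $\lambda(\divi f)=0$ when $f$ is a non-zero rational function on a \emph{smooth} curve $D\subset Y$. For any prime $\ell$, the maximal pro-$\ell$ extension of $\F$ is infinite, so the general choices below can be made after an unramified base change of $\ell$-power degree. By push-forward, the argument will show that $\lambda(\divi f)$ is killed by a power of $\ell$. Since $\ell$ is arbitrary, we may ignore this base change.

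Take $d-1$ general hypersurfaces of large degree containing $D$. By Bertini's theorem they cut out on $Y$ a curve $C_1$ that is smooth away from $D$ and that coincides with $D$ near any finite set of points of $D$ given in advance. Being a generically reduced complete intersection, $C_1$ is reduced. Lifting the equations gives an admissible curve $\cC_1\subset\X$ with special fibre $C_1$. Let $E_1$ be the union of the components of $C_1$ not in $D$, and let $\Sigma_1$ be the finite scheme $D\cap E_1$. In the same way choose $\cC_2$, $E_2$ and $\Sigma_2$, with $\Sigma_2$ disjoint from $\Sigma_1$.

By weak approximation we can write $f=f_1f_2$, where $f_i$ is regular along $\Sigma_i$ and restricts to $1$ on $\Sigma_i$. Extending $f_i$ by $1$ on $E_i$ gives a rational function on $C_i$ that is a unit at every point of $E_i$. So $\divi f_i$ is a principal Cartier divisor on $C_i$, supported in the smooth locus. Lift its points to divisors on $\cC_i$ that are \'etale over $\O$. The resulting line bundle lies in $\Pic^1\cC_i$, and hence $\lambda(\divi f_i)=0$.
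\end{proof}

\section{Covector fields on affine space}\label{sec:Hartogs}

The lemma of this section relies on a feature of characteristic $p$: there are many curves along which all coordinates but one have derivative zero.

\begin{lemma}\label{lem:Hartogs}
Let $U\subset\Aff^d_{\bar\F}$ be a dense open subset, let $f_1,\dots,f_d\colon U(\bar\F)\to\bar\F$ be arbitrary functions, and let $M\geq0$. Suppose that, for every non-constant polynomial map $\phi\colon\Aff^1\to\Aff^d$ of degree at most $p$ whose image meets $U$, the function
\[
s\mapsto\sum_if_i(\phi(s))\,\phi_i'(s)
\]
is given on $\phi^{-1}(U)$ by a polynomial of degree at most $M$. Then each $f_i$ is given on $U$ by a polynomial.
\end{lemma}

\begin{proof}
We first show that $f_1^p$ is a polynomial. Let $U'$ be the image of $U$ under the homeomorphism $(t_1,\dots,t_d)\mapsto(t_1^p,t_2,\dots,t_d)$, and define $h$ on $U'(\bar\F)$ by
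\[
h(t_1^p,t_2,\dots,t_d)=f_1(t_1,\dots,t_d)^p.
\]
Call a line \emph{transverse} if the first coordinate is non-constant on it. For $\phi(s)=(s,a_2+b_2s^p,\dots,a_d+b_ds^p)$, the hypothesis says that $f_1\circ\phi$ is a polynomial in $s$ of degree at most $M$. Its $p$th power is a polynomial in $s^p$ of degree at most $M$. Thus $h$ is a polynomial of degree at most $M$ along every transverse line that meets $U'$.

Choose linear coordinates $x_1,\dots,x_d$ all of whose axes are transverse. A function on a dense open set that is polynomial of degree at most $M$ in each variable separately agrees with a polynomial on a smaller dense open set. Indeed, by induction on $d$ this holds on each of $M+1$ hyperplanes $x_d=c_j$ meeting the open set, and Lagrange interpolation in $x_d$ gives the claim. So $h$ agrees with a polynomial on a dense open $U''\subset U'$. Every point of $U'$ lies on a transverse line meeting $U''$, so $h$ agrees with that polynomial on all of $U'$.

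By symmetry, each $f_i^p$ is given by a polynomial $F_i$. Now take $\phi(s)=a+bs$ with $a\in U(\bar\F)$ and $b\neq0$. The polynomial $\sum_iF_i(a+bs)\,b_i^p$ is the $p$th power of a polynomial in $s$, and differentiating at $s=0$ gives
\[
\sum_{i,j}\frac{\partial F_i}{\partial t_j}(a)\,b_i^pb_j=0.
\]
The monomials $b_i^pb_j$ are distinct, so all partial derivatives of the $F_i$ vanish. Hence each $F_i$ is the $p$th power of a polynomial, which agrees with $f_i$ on $U$.
\end{proof}

\section{Proof of Theorem~\ref{thm:form}}\label{sec:form}

Uniqueness of $\beta$ follows from non-degeneracy of the trace, and injectivity of $\chi\mapsto\beta$ follows from Proposition~\ref{prop:kernel}. We prove existence.

For an admissible curve $g\colon\cC\to\X$, the homomorphism $\chi\circ g_*\circ\epsilon$ factors through $\H^1(C,\O_C)$. By duality and Lemma~\ref{lem:exp}, there is a form $\omega_g\in\H^0(C,\omega_C)$ such that
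\begin{equation}\label{eq:curve}
\chi([gQ]-[gP])=\Tr_{\F'/\F_p}\omega_g(\tv{PQ})
\end{equation}
for all $\O'$ and all $P,Q\in\cC(\O')$ reducing to the same smooth point. We begin by constructing $\beta$ pointwise.

\begin{lemma}\label{lem:pointwise}
There is a Galois-equivariant family of covectors $\beta(y)\in T_y^*Y$, for $y\in Y(\bar\F)$, satisfying the formula of Theorem~\ref{thm:form}. For every admissible curve $g$ we have $g^*\beta=\omega_g$ at all smooth points of $C(\bar\F)$.
\end{lemma}

\begin{proof}
Let $y\in Y(\F')$, and identify the completed local ring of $\X_{\O'}$ at $y$ with $\O'[[t_1,\dots,t_d]]$. For $x\in(\O')^d$, let $P_x\in\X(\O')$ be the point with coordinates $px$, and put $h(x)=\chi([P_x]-[P_0])$.

Given $x,u\in(\O')^d$, map $Z=\Spec\O'[t]/(t^3-p^2t)$ to $\X$ by $t_i\mapsto px_i+tu_i$, and let $g\colon\cC\to\X$ be a smooth curve containing $Z$ as in Lemma~\ref{lem:smoothcurve}. The function $t$ is a local parameter on $C$ at the closed point of $Z$, and the sections $t=0$ and $t=\pm p$ of $Z$ map to $P_x$ and $P_{x\pm u}$. By~\eqref{eq:curve},
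\[
h(x\pm u)-h(x)=\pm\Tr_{\F'/\F_p}\omega_g(\partial_t).
\]
Hence $h(x+u)+h(x-u)=2h(x)$ for all $x,u$. Since $h(0)=0$ and $2$ is invertible in $\O'$, we get $h(a)+h(b)=2h((a+b)/2)=h(a+b)$. So $h$ is additive, and it factors through $(\F')^d=T_yY$. There is therefore a unique $\F'$-linear form $\beta_{\F'}(y)$ on $T_yY$ for which the formula of Theorem~\ref{thm:form} holds for $\O'$-points reducing to $y$.

Comparing with~\eqref{eq:curve} and using non-degeneracy of the trace gives $g^*\beta_{\F'}=\omega_g$ at the smooth $\F'$-points of any admissible curve. The curves just constructed realise every vector $\bar u\in T_yY$ as $dg(\partial_t)$. It follows that $\beta_{\F''}(y)(\bar u)=\omega_g(\partial_t)=\beta_{\F'}(y)(\bar u)$ for every finite extension $\F''/\F'$, so $\beta(y)$ is independent of the field used to define it. It is Galois-equivariant because conjugate points have the same class in $\CH_0(X)$.
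\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:form}]
By Galois descent, it suffices to show that $\beta$ is given by a regular $1$-form on $Y_{\bar\F}$ near each point $y\in Y(\bar\F)$. We enlarge $\O'$ whenever necessary.

Embed $\X$ in projective space. By Bertini's theorem, $d$ general quadrics $q_1,\dots,q_d$ through $y$ cut out a finite reduced subscheme of $Y_{\bar\F}$. Choose a quadric $q_0$ missing this subscheme, and lift all the $q_i$ to $\O'$. They define a morphism $\pi\colon\X_{\O'}\to\P^d_{\O'}$, which is finite, and is flat because both schemes are regular. On the geometric special fibre, $\pi$ is \'etale over an open neighbourhood $U$ of $\pi(y)=0\in\Aff^d$.

Let $b$ be a regular function on $\pi^{-1}(\Aff^d_{\bar\F})$, and choose $N$ such that $bq_0^N$ extends to a section of $\pi^*\O(N)$ on $Y_{\bar\F}$. For $u\in U(\bar\F)$, define
\[
\beta_b(u)=\sum_{\pi(z)=u}b(z)\beta(z)\in T_u^*\Aff^d,
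\]
where the cotangent spaces are identified by means of $\pi$. We check that the components of $\beta_b$ satisfy the hypothesis of Lemma~\ref{lem:Hartogs}, with $M=Np$.

Let $\phi\colon\Aff^1\to\Aff^d$ have degree $\delta$, where $1\leq\delta\leq p$, and suppose that its image meets $U$. Lifting its coefficients gives a morphism $\P^1_{\O'}\to\P^d_{\O'}$ of degree $\delta$. Let $\cC$ be the fibre product of this morphism and $\pi$. The special fibre $C$ is finite and flat over $\P^1$, and \'etale over the non-empty open set $\phi^{-1}(U)$. It is therefore reduced, and $g\colon\cC\to\X$ is admissible. Now $b\omega_g$ is a section of $\omega_C$ twisted by the pull-back of $\O_{\P^1}(N\delta\cdot\infty)$, so its trace to $\P^1$ is a section of $\Omega^1_{\P^1}(N\delta\cdot\infty)$. This trace has the form $G(s)\,ds$, with $G$ a polynomial of degree at most $Np$. Over $\phi^{-1}(U)$ the trace is the sum over the fibres, and so by Lemma~\ref{lem:pointwise} it equals $\phi^*\beta_b$.

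Lemma~\ref{lem:Hartogs} now shows that $\beta_b$ is a regular $1$-form on $U$. After shrinking $U$ around $0$, choose functions $b_i$ as above that form a basis of $\O(\pi^{-1}U)$ over $\O(U)$, and let $(b_i^\vee)$ be the dual basis for the trace form. For $z,z'$ in the same fibre, $\sum_ib_i^\vee(z)b_i(z')$ is $1$ if $z=z'$ and $0$ otherwise. Hence $\beta=\sum_ib_i^\vee\,\pi^*\beta_{b_i}$ on $\pi^{-1}(U)$, and this is a regular form.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Torsors and the Albanese map}\label{sec:torsors}
By the Lang--Weil estimates and Hensel's lemma, $X$ has points over all unramified extensions of large degree. So it carries a zero-cycle of degree one. In particular there is an Albanese morphism $X\to A$ defined over $k$. It identifies $\Pi/\Pi_\tors$ with the full Tate module $TA$. By the N\'eron--Ogg--Shafarevich criterion, $A$ extends to an abelian scheme $\cA$ over $\O$.

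Let $M$ be a finite Galois module over $k$. Because of the zero-cycle of degree one, the Hochschild--Serre spectral sequence gives an exact sequence
\[
0\to\H^1(k,M)\to\H^1(X,M)\to\Hom_{\Gal(\bar k/k)}(\Pi,M)\to0.
\]
We call the image of $\tau\in\H^1(X,M)$ in the right-hand group its \emph{type}. Evaluation and corestriction give a homomorphism $A_0(X)\to\H^1(k,M)$, $z\mapsto\tau(z)$, which depends only on the type of $\tau$. For the type $\Pi\to\Pi/n$, this defines $\alpha_n$. For the type $\Pi\to TA/n=A[n]$, it is the Albanese map followed by the Kummer map.

Write $A^1(k)$ for the kernel of $A(k)\to\cA(\F)$, and $\gamma=\dim A$. As $p$ is odd and $k$ is unramified, the logarithm identifies $A^1(k)$ with $\Z_p^{\gamma[k:\Q_p]}$. The next lemma is known; see~\cite{Kai} for more general results on the Albanese cokernel.

\begin{lemma}\label{lem:alb}
The Albanese map sends $A_0(X)$ onto $A(k)$, and $\ker(\spe)$ onto $A^1(k)$.
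\end{lemma}

\begin{proof}
The Albanese morphism extends to $\X\to\cA$, so $\ker(\spe)$ maps into $A^1(k)$. Let $\cC\subset\X$ be a smooth complete intersection curve over $\O$, with Jacobian $\mathcal J$. By the Lefschetz theorem, $\mathcal J_k\to A$ is surjective with connected kernel. When the absolute ramification index is less than $p-1$, a short exact sequence of abelian varieties with good reduction extends to a short exact sequence of abelian schemes~\cite[7.5, Theorem~4]{BLR}. Lang's theorem and Hensel's lemma then show that $\Pic^0\cC=\mathcal J(\O)\to\cA(\O)$ and $\Pic^1\cC\to A^1(k)$ are surjective.
\end{proof}

\subsection{The torsion-free case}

\begin{proposition}\label{prop:torsionfree}
If $\Pi$ is torsion-free, then $T(X)$ is divisible.
\end{proposition}

\begin{proof}
We first bound $h^0(Y,\Omega^1_Y)$, by an argument of James Newton recorded in the introduction to~\cite{BN}. We have $\dim_{\F_p}\H^1(\bar X,\Z/p)=2\gamma$. Since $k$ is unramified and $1\leq p-2$, the comparison theorem of Fontaine and Messing (\cite{FM}; see also~\cite[\S3]{BM}) gives $\dim_\F\H^1_{\mathrm{dR}}(Y)=2\gamma$. Since $Y$ lifts to $W_2(\F)$, its Hodge--de Rham spectral sequence degenerates in total degrees less than $p$~\cite[Corollaire~2.5]{DI}. So $h^0(Y,\Omega^1_Y)+h^1(Y,\O_Y)=2\gamma$. By semicontinuity $h^1(Y,\O_Y)\geq\gamma$, and hence $h^0(Y,\Omega^1_Y)\leq\gamma$.

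Put $K=\ker(\spe)$. Theorem~\ref{thm:form} now gives
\[
\dim_{\F_p}K/p\leq\gamma[k:\Q_p]=\dim_{\F_p}A^1(k)/p.
\]
By Lemma~\ref{lem:alb} there is an exact sequence
\[
0\to K\cap T(X)\to K\to A^1(k)\to0.
\]
It remains exact modulo every prime, because $A^1(k)$ is torsion-free. Modulo $p$, the inequality shows that $K\cap T(X)$ is $p$-divisible. Modulo $\ell\neq p$, Proposition~\ref{prop:kernel} shows that it is $\ell$-divisible.

It remains to see that $T(X)\subset K$. Let $z\in T(X)$. Since $\Pi=TA$, every type factors through some $A[n]$, so $\tau(z)=0$ for every torsor $\tau$. A class $\tau_0\in\H^1(Y,\Z/n)$ lifts to a class $\tau$ on $\X$, and by Lemma~\ref{lem:unramified} the element $\tau(z)$ is the image of $\tau_0(\spe z)$ under the injection $\H^1(\F,\Z/n)\to\H^1(k,\Z/n)$. So $\spe z$ is in the kernel of the reciprocity map $\CH_0(Y)\to\pi_1^{\mathrm{ab}}(Y)$. This map is injective, by the theorem of Kato and Saito~\cite{KS}.
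\end{proof}

\subsection{Removing torsion}
We will use the following facts about a commutative finite flat group scheme $G$ over $\O$.
\begin{itemize}
\item We have $\H^2(\O,G)=0$, and $\H^1(\O,G)\to\H^1(k,G)$ is injective~\cite[III, Lemma~1.1]{Mi}.
\item There is a closed embedding of $G$ in a projective abelian scheme over $\O$ (Raynaud; see~\cite[Th\'eor\`eme~3.1.1]{BBM}).
\item Since the absolute ramification index is less than $p-1$, the generic fibre functor on such group schemes is fully faithful, and their morphisms have finite flat kernels, images and cokernels~\cite[Corollaire~3.3.6]{Ra2}.
\end{itemize}
Torsors like the one in the next proof are used for a different purpose in~\cite[\S2]{BMS}.

\begin{lemma}\label{lem:bundle}
Each $\Pi/n$ extends to a finite flat group scheme $G_n$ over $\O$. Moreover, there are an abelian scheme $\cB/\O$ and a $\cB$-torsor $f\colon\X'\to\X$, with $\X'$ projective, such that $\Pi'=\pi_1^{\mathrm{ab}}(\bar X')$ is torsion-free. Writing $B=\cB_k$, the inclusion of a fibre and the map $f$ give an exact sequence
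\begin{equation}\label{eq:Pi}
0\to TB\to\Pi'\to\Pi\to0.
\end{equation}
\end{lemma}

\begin{proof}
The scheme $\Pic^\tau_{\X/\O}$ is proper over $\O$~\cite[8.4]{BLR}. So the schematic closure $N$ of $\Pic_{X/k}[n]$ in it is finite and flat. Its Cartier dual $G_n$ has generic fibre $\Pi/n$. By~\cite[Proposition~6.2.1]{Ra1}, the first higher direct image of $G_n$ along $\X\to\Spec\O$ is the sheaf of homomorphisms from $N$ to $\Pic_{\X/\O}$. As $\H^2(\O,G_n)=0$, the inclusion of $N$ comes from a $G_n$-torsor $\mathcal T\to\X$. Up to sign, its type is the projection $\Pi\to\Pi/n$.

Now choose $n$ killing $\Pi_\tors$, embed $G_n$ in a projective abelian scheme $\cB$, and let $\X'$ be the contracted product $\mathcal T\times^{G_n}\cB$. This is a $\cB$-torsor over $\X$, so it is smooth over $\O$ with geometrically connected fibres. It is also a $G_n$-torsor over $\X\times(\cB/G_n)$, so it is projective. The second description gives
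\[
\pi_1(\bar X')=\pi_1(\bar X)\times_{\Pi/n}T(B/G_n).
\]
Since $T(B/G_n)$ is abelian and maps onto $\Pi/n$ with kernel $TB$, we obtain $\Pi'=\Pi\times_{\Pi/n}T(B/G_n)$ and the sequence~\eqref{eq:Pi}. The torsion subgroup of $\Pi'$ is $\Pi_\tors\cap n\Pi$, which is zero by the choice of $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $f\colon\X'\to\X$ as in Lemma~\ref{lem:bundle}. Let $A'$ be the Albanese variety of $X'$, with model $\cA'$, so that $TA'=\Pi'$. The action of $B$ on $X'$ induces translation on $A'$ through a homomorphism $\iota\colon B\to A'$, and $T\iota$ is the first map of~\eqref{eq:Pi}.

Every $\cB$-torsor over $\O'$ is trivial, by Lang's theorem. So Lemma~\ref{lem:unramified} shows that $f_*\colon A_0(X')\to A_0(X)$ is surjective. The subgroup $\Delta=f_*T(X')$ is divisible by Proposition~\ref{prop:torsionfree}. By Lemma~\ref{lem:alb} we have $A_0(X')/T(X')=A'(k)$. If $z_1$ is a zero-cycle of degree one on $X'$ and $b\in B(k)$, then $b\cdot z_1-z_1$ has Albanese image $\iota(b)$ and is killed by $f_*$. Thus $f_*$ induces a surjection
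\[
u\colon A'(k)/\iota B(k)\to A_0(X)/\Delta.
\]

Let $n\geq1$ be arbitrary. By~\eqref{eq:Pi}, the sequence $B[n]\to A'[n]\to\Pi/n\to0$ is exact. It extends to an exact sequence $\cB[n]\to\cA'[n]\to G_n\to0$ in which all kernels are finite and flat. Since $\H^2(\O,-)$ vanishes on these kernels, and $\H^1(\O,-)$ vanishes on abelian schemes, we obtain an exact sequence
\[
B(k)/n\to A'(k)/n\to\H^1(\O,G_n)\to0.
\]
A torsor on $X$ of type $\Pi\to\Pi/n$ pulls back to a torsor on $X'$ of type $\Pi'\to A'[n]\to\Pi/n$. So the composite
\[
\bigl(A'(k)/\iota B(k)\bigr)/n\xrightarrow{\ u\ }A_0(X)/n\xrightarrow{\ \alpha_n\ }\H^1(k,\Pi/n)
\]
is induced by the Kummer map of $A'$. We have just seen that it is injective, with image $\H^1(\O,G_n)$. The first arrow is surjective, so it is bijective, and~\eqref{it:modn} follows.

It also follows that an element of $\ker u$ is divisible by every $n$ in the profinite group $A'(k)/\iota B(k)$, and so is zero. Hence $u$ is an isomorphism, and $\Delta=\bigcap_nnA_0(X)$.

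Finally, the map $A'\to A$ induced by $f$ is surjective on Tate modules. Its kernel is therefore an abelian variety $B_1$, and $TB_1$ is the preimage of $\Pi_\tors$ in $\Pi'$. So $\iota\colon B\to B_1$ is an isogeny with kernel $\Pi_\tors$. It extends to an isogeny of abelian schemes, whose kernel $G_\tors$ is finite and flat. Via $u$ we get
\[
T(X)/\Delta\cong B_1(k)/\iota B(k)\cong\H^1(\O,G_\tors).
\]
A divisible subgroup is a direct summand, so~\eqref{it:div} follows.
\end{proof}

\section{Ramified base fields}\label{sec:ramified}

In this section $k$ has absolute ramification index $e\geq2$ and uniformiser $\varpi$. We prove the following.

\begin{proposition}\label{prop:ramified}
There are a variety $X/k$ with good reduction and a class $z\in\CH_0(X)$ that is orthogonal to $\Br X$ but is not divisible by $p$.
\end{proposition}

The idea is to find a surface whose special fibre has more $1$-forms than the Brauer group can account for. That lifting over a ramified base permits pathological $1$-forms was shown by W.~Lang~\cite{La}. We use instead the quotient construction of Godeaux, Serre and Raynaud~\cite{Ra3}, applied to a Heisenberg group scheme.

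\subsection{A surface with many $1$-forms}

\begin{lemma}\label{lem:surface}
Let $r\geq1$. Over some $\O'$ there is a smooth projective relative surface $\cS$, with geometrically connected generic fibre $S$ and special fibre $Y$, such that
\[
\pi_1^{\mathrm{ab}}(\bar S)\cong(\Z/p)^{2r}\qquad\text{and}\qquad h^0(Y,\Omega^1_Y)\geq r^2+2r.
\]
\end{lemma}

\begin{proof}
Since $p$ is a product of two non-units in $\O$, there is a group scheme $G$ of order $p$ over $\O$ with special fibre $\alpha_p$~\cite{OT}. Its Cartier dual $G^\vee$ also has special fibre $\alpha_p$. Let $H$ be the scheme $G^r\times(G^\vee)^r\times\mu_p^{r^2}$, with the group law
\[
(x,y,t)(x',y',t')=\bigl(x+x',\ y+y',\ (t_{ij}t'_{ij}\langle x_i,y_j'\rangle)_{i,j}\bigr),
\]
where $\langle\ ,\ \rangle$ now denotes the Cartier pairing. The abelianisation of $H(\bar k)$ is $(\Z/p)^{2r}$. Put $N=r^2+2r$. The coordinate ring of $H_\F$ is $\F[w_1,\dots,w_N]/(w_1^p,\dots,w_N^p)$.

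Let $R$ be the direct sum of the trivial and the regular representations of $H$, and let $\mathbf P$ be the projective space of lines in $R^s$. Let $\mathcal U\subset\mathbf P$ be the open subscheme where the $s$ components span $R$. An element of $H$ fixing a point of $\mathcal U$ acts on $R$ by a scalar, which must be $1$. So $H$ acts freely on $\mathcal U$. For large $s$, the complement of $\mathcal U$ has codimension at least $3$ in each fibre. The quotient $\mathbf P/H$ is projective, and its open subscheme $\mathcal U/H$ is smooth over $\O$ by flat descent.

Let $U\to W$ be the special fibre of $\mathcal U\to\mathcal U/H$; it is a homeomorphism. If $z$ is a local function on $U$, then $z^p$ is invariant, and so is a function on $W$. The map $z\mapsto d(z^p)\in\Omega^1_W$ vanishes on $\O_W$, and is a derivation when $\O_U$ acts on $\Omega^1_W$ through $p$th powers. It therefore factors through $\Omega^1_{U/W}$, which is free of rank $N$ because $U\to W$ is an $H_\F$-torsor. Let $\eta_1,\dots,\eta_N\in\H^0(W,\Omega^1_W)$ be the images of a basis.

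These forms are linearly independent at every point. To see this, choose local functions $z_i$ whose differentials form a basis of $\Omega^1_{U/W}$. By Nakayama's lemma and a comparison of ranks, $\O_U=\O_W[Z_1,\dots,Z_N]/(Z_i^p-z_i^p)_i$. Since $U$ is smooth, the Jacobian criterion shows that the $d(z_i^p)$ are independent at every point. They differ from the $\eta_i$ by an invertible matrix.

Choose distinct points $y_1,\dots,y_N\in W(\bar\F)$ and tangent vectors $v_i$ at $y_i$ with $\eta_j(v_i)=\delta_{ij}$. By Bertini's theorem, $\dim W-2$ general hypersurfaces of large degree containing the $v_i$ cut out on $(\mathbf P/H)_{\bar\F}$ a smooth surface contained in $W$. The $\eta_j$ remain linearly independent on this surface. Lifting the equations to some $\O'$ gives a smooth projective surface $\cS\subset(\mathcal U/H)_{\O'}$. Its preimage in $\mathbf P$ is a complete intersection, so the fibres of $\cS$ are geometrically connected. The preimage of $\bar S$ is a smooth complete intersection surface, hence simply connected. So $\pi_1(\bar S)\cong H(\bar k)$.
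\end{proof}

\subsection{Two estimates}
Fix $\cS$ as in Lemma~\ref{lem:surface}. We now let $k'$ run through the unramified extensions over which $\cS$ is defined, and keep the letters $\cS,S,Y$ for the base changes. Put $m=[\F':\F_p]$. We write $O(1)$ for a quantity bounded independently of $k'$. Dimensions are taken over $\F_p$.

\begin{lemma}\label{lem:lower}
We have $\dim\CH_0(S)/p\geq(r^2+2r)m-O(1)$.
\end{lemma}

\begin{proof}
Let $\cS_2$ be the reduction of $\cS$ modulo $\varpi^2$. Since $e\geq2$, it is locally isomorphic to the trivial deformation of $Y$ over $\F'[\varpi]/(\varpi^2)$. As $2$ is invertible, van der Kallen's computation~\cite{vdK} of $K_2$ of the dual numbers gives an exact sequence of Zariski sheaves
\[
0\to\Omega^1_Y\to\cK_{2,\cS_2}\to\cK_{2,Y}\to0.
\]
The first map sends $a\dlog b$ to $\{1+\varpi\tilde a,\tilde b\}$ for any lifts $\tilde a,\tilde b$, and so does not depend on the local trivialisations. Put $M=\H^2(Y,\cK_{2,\cS_2})$. By Bloch's formula we obtain an exact sequence
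\[
\H^1(Y,\cK_2)/p\to\H^2(Y,\Omega^1_Y)\to M\to\CH_0(Y).
\]

The sheaf $\cK_{2,Y}$ has no $p$-torsion, and $\cK_{2,Y}/p\cong\Omega^2_{Y,\log}$~\cite{GeL}. So $\H^1(Y,\cK_2)/p$ embeds in $\H^1_{\mathrm{Zar}}(Y,\Omega^2_{\log})$, and hence in $\H^1_{\text{\'et}}(Y,\Omega^2_{\log})$. The latter group is dual to $\H^2_{\text{\'et}}(Y,\Z/p)$ by~\cite{Mi2}, and so has dimension $O(1)$. By Serre duality, $\dim\H^2(Y,\Omega^1_Y)\geq(r^2+2r)m$. The group $\CH_0(Y)$ is finitely generated~\cite{KS}, so $M$ is too, and
\[
\dim M/p\geq\dim M[p]\geq(r^2+2r)m-O(1).
\]

By Bloch's case of the Gersten conjecture~\cite{Bl}, we have $\CH^2(\cS)=\H^2(\cS,\cK_2)$. The restriction map from this group to $M$ is surjective, by the main theorem of L\"uders~\cite{Lu}. Finally, $\CH_0(S)$ is the cokernel of $\Pic Y\to\CH^2(\cS)$, and $\dim(\Pic Y)/p=O(1)$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $\Lambda\subset A_0(S)$ be the left kernel of the Brauer--Manin pairing. Then $\dim\,(A_0(S)/\Lambda)/p\leq2rem+O(1)$.
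\end{lemma}

\begin{proof}
Put $E=\Br S/\Br k'$. The kernel of $E\to\Br\bar S$ embeds in $\H^1(k',\Pic\bar S)$, and $(\Br\bar S)[p]$ is finite. The group $\Pic\bar S$ is an extension of a lattice by a Galois module $V$ of dimension $2r$ over $\F_p$. The $p$-torsion in the first cohomology of a lattice has dimension at most its rank. Tate's Euler characteristic formula gives $\dim\H^1(k',V)\leq2r(em+2)$. So $\dim E[p]\leq2rem+O(1)$.

The group $A_0(S)/\Lambda$ is a subgroup of the profinite group $\Hom(E,\Q/\Z)$. Any finite set of closed points of $S$ lies on a smooth, projective, geometrically connected curve $D\subset S$. The group $\Pic^0D$ is compact and pairs continuously with $\Br D$~\cite{Li}. So any finite subset of $A_0(S)/\Lambda$ lies in a subgroup $\Gamma\subset A_0(S)/\Lambda$ that is closed in $\Hom(E,\Q/\Z)$. The pro-$p$ part of $\Gamma$ is a submodule of a $\Z_p$-module with $\dim E[p]$ generators, so $\dim\Gamma/p\leq\dim E[p]$. The same bound therefore holds for $A_0(S)/\Lambda$.
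\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ramified}]
Take $r=2e$, so that $r^2+2r>2re$. For large $m$, Lemmas~\ref{lem:lower} and~\ref{lem:upper} show that some $z'\in\Lambda$ is not divisible by $p$. We may also assume that $S$ has a $k'$-point $s_0$.

Let $X$ be the Weil restriction of $S$ from $k'$ to $k$. It has good reduction because $\O'/\O$ is \'etale, and $X_{k'}$ is the product of the conjugates of $S$ under $\Gal(k'/k)$. Embed $S$ in $X_{k'}$ as the first factor, using the conjugates of $s_0$ in the others, and let $j\colon S\to X$ be the resulting morphism. By the projection formula, $z=j_*z'$ is orthogonal to $\Br X$. The class $z_{k'}$ is a sum of cycles of degree zero, one on each factor, so its push-forward to the first factor is $z'$. Hence $z$ is not divisible by $p$.
\end{proof}

\section{Applications}\label{sec:apps}

\begin{proof}[Proof of Theorem~\ref{thm:GH}]
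Recall that $K(k;A_1,\dots,A_r)$ is generated by multilinear symbols $\{a_1,\dots,a_r\}_{L/k}$, with $L/k$ finite and $a_i\in A_i(L)$. They are subject to the projection formula and to the relations
\[
\sum_vv(h)\{g_1(v),\dots,g_r(v)\}_{k(v)/k}=0,
\]
where $h$ is a non-zero function on a smooth projective curve, $v$ runs over the closed points of that curve, and the $g_i$ are morphisms from it to the $A_i$. Put $A=A_1\times\dots\times A_r$. By these relations, sending a closed point of $A$ to the symbol of its coordinates defines a homomorphism $\CH_0(A)\to K(k;A_1,\dots,A_r)$. The symbol $\{a_1,\dots,a_r\}_{L/k}$ is the image of the push-forward from $A_L$ of
\[
([a_1]-[0])\times\dots\times([a_r]-[0]),
\]
which lies in $T(A)$ because $r\geq2$. So $K(k;A_1,\dots,A_r)$ is a quotient of $T(A)$, and this group is divisible by Theorem~\ref{thm:main}.

Now let $X=C_1\times\dots\times C_d$ be as in Conjecture~\ref{conj:GH}. The curves may have bad reduction, but their Jacobians $J_i$ have good reduction. By~\cite[Corollary~2.4.1]{RS}, $T(X)$ is the direct sum of the groups $K(k;J_{i_1},\dots,J_{i_r})$ with $r\geq2$ and $i_1<\dots<i_r$. It is therefore divisible.
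\end{proof}

\begin{remark}\label{rmk:two}
Let $k/\Q_2$ be unramified. A Hilbert symbol computation of the kind made in~\cite{RS} shows that the statement of Conjecture~\ref{conj:GH} fails over $k$. Let $\mathcal E/\O$ be the canonical lift of an ordinary elliptic curve, with generic fibre $E$. Then $\mathcal E[2]\cong\mu_2\times\Z/2$, and $E(k)/2=\H^1(\O,\mathcal E[2])$. So there is a torsor $\tau\in\H^1(E,\mu_2)$, trivial at the origin, whose values on $E(k)$ fill out $\O^\times/2$. The Brauer class $\mathrm{pr}_1^*\tau\cup\mathrm{pr}_2^*\tau$ takes the value $(\tau(a),\tau(b))$ on $([a]-[0])\times([b]-[0])\in T(E\times E)$. The quadratic Hilbert symbol of $k$ is non-trivial on pairs of units, so $T(E\times E)$ is not $2$-divisible.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:Br}]
Poincar\'e duality and local duality identify $\H^{2d}(X,\mu_n^{\otimes d})$ with the dual of $\H^2(X,\mu_n)$. By the Kummer sequence, a zero-cycle has trivial class in $\H^{2d}(X,\mu_n^{\otimes d})$ if and only if it is orthogonal to $(\Br X)[n]$. So, if $k$ is ramified, Proposition~\ref{prop:ramified} shows that both~\eqref{it:left} and~\eqref{it:cycle} fail.

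Suppose that $k$ is unramified, and let $z\in\CH_0(X)$ be orthogonal to $(\Br X)[n]$. Pairing with constant classes shows that $n$ divides $\deg z$. Subtracting $\deg z$ times a zero-cycle of degree one, we may assume $z\in A_0(X)$. Let $\tau$ be a torsor of type $\Pi\to\Pi/n$. For every $c\in\H^1(k,\Hom(\Pi/n,\mu_n))$, the class $\tau\cup c$ defines an element of $(\Br X)[n]$ whose value on $z$ is $\alpha_n(z)\cup c$. By local duality $\alpha_n(z)=0$, so $z\in nA_0(X)$ by Theorem~\ref{thm:main}\eqref{it:modn}. This proves~\eqref{it:cycle}. It also shows that the left kernel is contained in $\bigcap_nnA_0(X)$, which is divisible by Theorem~\ref{thm:main}\eqref{it:div}. Since $\Br X$ is torsion, the left kernel contains every divisible subgroup, and~\eqref{it:left} follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBM} P.~Berthelot, L.~Breen and W.~Messing. \emph{Th\'eorie de Dieudonn\'e cristalline II}. Lecture Notes in Math.\ 930, Springer, 1982.

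\bibitem{BMS} B.~Bhatt, M.~Morrow and P.~Scholze. Integral $p$-adic Hodge theory. \emph{Publ. Math. IH\'ES} 128, 2018.

\bibitem{Bl} S.~Bloch. A note on Gersten's conjecture in the mixed characteristic case. \emph{Contemp. Math.} 55, 1986.

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud. \emph{N\'eron models}. Springer, 1990.

\bibitem{BM} C.~Breuil and W.~Messing. Torsion \'etale and crystalline cohomologies. \emph{Ast\'erisque} 279, 2002.

\bibitem{BN} M.~Bright and R.~Newton. Evaluating the wild Brauer group. \emph{Invent. Math.} 234, 2023.

\bibitem{CT} J.-L.~Colliot-Th\'el\`ene. L'arithm\'etique du groupe de Chow des z\'ero-cycles. \emph{J. Th\'eor. Nombres Bordeaux} 7, 1995.

\bibitem{DI} P.~Deligne and L.~Illusie. Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham. \emph{Invent. Math.} 89, 1987.

\bibitem{EW} H.~Esnault and O.~Wittenberg. On the cycle class map for zero-cycles over local fields. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.

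\bibitem{FM} J.-M.~Fontaine and W.~Messing. $p$-adic periods and $p$-adic \'etale cohomology. \emph{Contemp. Math.} 67, 1987.

\bibitem{GH} E.~Gazaki and T.~Hiranouchi. Divisibility results for zero-cycles. \emph{Eur. J. Math.} 7, 2021.

\bibitem{GL} E.~Gazaki and I.~Leal. Zero-cycles on a product of elliptic curves over a $p$-adic field. arXiv:1802.03823.

\bibitem{GR} E.~Gazaki and J.~Rathore. Zero-cycles on quasi-projective surfaces over $p$-adic fields. arXiv:2507.20076.

\bibitem{GeL} T.~Geisser and M.~Levine. The $K$-theory of fields in characteristic $p$. \emph{Invent. Math.} 139, 2000.

\bibitem{Kai} W.~Kai. A higher-dimensional generalization of Lichtenbaum duality in terms of the Albanese map. \emph{Compos. Math.} 152, 2016.

\bibitem{vdK} W.~van der Kallen. Le $K_2$ des nombres duaux. \emph{C. R. Acad. Sci. Paris} 273, 1971.

\bibitem{KS} K.~Kato and S.~Saito. Unramified class field theory of arithmetical surfaces. \emph{Ann. of Math.} 118, 1983.

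\bibitem{KEW} M.~Kerz, H.~Esnault and O.~Wittenberg. A restriction isomorphism for cycles of relative dimension zero. \emph{Camb. J. Math.} 4, 2016.

\bibitem{KeS} M.~Kerz and S.~Saito. Chow group of $0$-cycles with modulus and higher-dimensional class field theory. \emph{Duke Math. J.} 165, 2016.

\bibitem{KR} A.~Krishna and J.~Rathore. Unramified cohomology and Brauer--Manin pairing. arXiv:2609.09127.

\bibitem{La} W.~E.~Lang. Examples of liftings of surfaces and a problem in de Rham cohomology. \emph{Compositio Math.} 97, 1995.

\bibitem{Li} S.~Lichtenbaum. Duality theorems for curves over $p$-adic fields. \emph{Invent. Math.} 7, 1969.

\bibitem{Lu} M.~L\"uders. Algebraization for zero-cycles and the $p$-adic cycle class map. \emph{Math. Res. Lett.} 26, 2019.

\bibitem{Mi2} J.~S.~Milne. Duality in the flat cohomology of a surface. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 9, 1976.

\bibitem{Mi} J.~S.~Milne. \emph{Arithmetic duality theorems}. Second edition, BookSurge, 2006.

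\bibitem{PS} R.~Parimala and V.~Suresh. Zero-cycles on quadric fibrations: finiteness theorems and the cycle map. \emph{Invent. Math.} 122, 1995.

\bibitem{Po} B.~Poonen. Bertini theorems over finite fields. \emph{Ann. of Math.} 160, 2004.

\bibitem{RS} W.~Raskind and M.~Spiess. Milnor $K$-groups and zero-cycles on products of curves over $p$-adic fields. \emph{Compositio Math.} 121, 2000.

\bibitem{Ra1} M.~Raynaud. Sp\'ecialisation du foncteur de Picard. \emph{Publ. Math. IH\'ES} 38, 1970.

\bibitem{Ra2} M.~Raynaud. Sch\'emas en groupes de type $(p,\dots,p)$. \emph{Bull. Soc. Math. France} 102, 1974.

\bibitem{Ra3} M.~Raynaud. ``$p$-torsion'' du sch\'ema de Picard. \emph{Ast\'erisque} 64, 1979.

\bibitem{SS} S.~Saito and K.~Sato. A finiteness theorem for zero-cycles over $p$-adic fields. \emph{Ann. of Math.} 172, 2010.

\bibitem{So} M.~Somekawa. On Milnor $K$-groups attached to semi-abelian varieties. \emph{$K$-Theory} 4, 1990.

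\bibitem{OT} J.~Tate and F.~Oort. Group schemes of prime order. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 3, 1970.

\end{thebibliography}

\end{document}
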